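\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{notation}{Notations}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\P{\mathbb P}\def\D{\mathbb D}\def\K{\mathbb K}
\def\cM{\mathcal M}\def\cH{\mathcal H}\def\un{{\underline n}}
\def\rat{\mathrm{Rat}}\def\bif{\mathrm{bif}}\def\Stab{\mathrm{Stab}}
\def\Res{\mathrm{Res}}\def\vol{\mathrm{vol}}\def\Fix{\mathrm{Fix}}
\def\la{\langle}\def\ra{\rangle}

\title[Hyperbolic components in large degree]{Hyperbolic components of
rational maps in large degree: Hurwitz numbers and the mass of the
bifurcation measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

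\begin{document}

\begin{abstract}
Let $\cM_d$ be the moduli space of degree $d$ rational maps. We prove that
the mass of its bifurcation measure, whose value is known only for $d=2$, is
asymptotic to $(2d-2)!/(d!\,d^{d+1})$ as $d\to\infty$. This follows from
counting results which are uniform in the periods:
\begin{itemize}
\item up to relabelling equal periods, the number of hyperbolic components
with $2d-2$ attracting cycles of periods $n_1,\dots,n_{2d-2}\geq4$ is
asymptotic to the Hurwitz number times $\prod_jd^{n_j-1}$;
\item in large degree every list of periods at least $4$ occurs, and a single
lower bound on the periods suffices in all degrees;
\item Hurwitz's count of maps with prescribed critical values extends
asymptotically to prescribed iterated critical values.
\end{itemize}
The main step is an inequality between divisor classes. It shows that along a
degenerating family a critical value rarely falls into a hole of the limit
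map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a holomorphic family of rational maps of degree $d\geq2$, the parameters
near which the Julia set fails to move continuously form the
\emph{bifurcation locus}. DeMarco \cite{DeM} showed that this set is the
support of the current $T_\bif=dd^cL$, where $L(f)$ is the Lyapunov exponent
of the measure of maximal entropy of $f$. The moduli space
$\cM_d=\rat_d/\mathrm{PSL}_2(\C)$ has dimension $2d-2$, and it carries the
\emph{bifurcation measure}
\[\mu_\bif:=T_\bif^{2d-2}\]
of Bassanelli and Berteloot \cite{BB}. This measure is finite and non-zero,
and it describes the distribution of postcritically finite maps
\cite{GOV,YZ,Ga}. Its total mass is the natural volume of $\cM_d$.

Gauthier, Okuyama and Vigny found that this volume counts hyperbolic
components. Say that a component has \emph{type} $\un=(n_1,\dots,n_{2d-2})$
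if its maps have $2d-2$ distinct attracting cycles of exact periods
$n_1,\dots,n_{2d-2}$, and let $N(\un)$ be the number of such components in
$\cM_d$. Write $|\un|=\sum_jn_j$, and let $\Stab(\un)$ be the group of
permutations of the indices which preserve $\un$. They proved in \cite{GOV}
that, for fixed $d$,
\begin{equation}\label{eq:GOV}
\frac{\#\Stab(\un)\cdot N(\un)}{d^{|\un|}}\longrightarrow\int_{\cM_d}\mu_\bif
\qquad\text{as }\min_jn_j\to\infty .
\end{equation}
From the count of quadratic components by Kiwi and Rees \cite{KR} they deduced
\begin{equation}\label{eq:M2}
\int_{\cM_2}\mu_\bif=\frac13-\frac18\sum_{n\geq1}\frac{\phi(n)}{(2^n-1)^2}
=0.1875\ldots,
\end{equation}
where $\phi$ is Euler's function.

Two questions remain. The first is the size of the constant in
\eqref{eq:GOV}. To our knowledge, neither its value for any $d\geq3$ nor its
growth with $d$ has been determined. The second, raised in \cite[\S7]{GOV}, is
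how large the periods must be for $N(\un)$ to be positive. We answer both
questions in large degree.

\begin{notation}
Throughout, $m:=2d-2$ and
\[h_d:=\frac{(2d-2)!}{d!}\,d^{d-3}\]
is the \emph{Hurwitz number}. It counts the degree $d$ covers $\P^1\to\P^1$
with $m$ prescribed simple branch points, each with weight
$1/\#\mathrm{Aut}$. The letter $C$ and the constants implied by $O(\cdot)$ are
absolute: they depend neither on $d$ nor on $\un$.
\end{notation}

\subsection*{Statement of the main results}

Our first result gives the volume of $\cM_d$.

\begin{Theorem}\label{tm:mass}
As $d\to\infty$,
\[\int_{\cM_d}\mu_\bif=\frac{(2d-2)!}{d!\,d^{d+1}}\left(1+O(d^{-1/54})\right)
\sim\frac{1}{2\sqrt2\,d^3}\left(\frac4e\right)^d.\]
\end{Theorem}

This is an analogue for rational maps of the large genus asymptotics of
Weil--Petersson volumes \cite{MZ} and of Masur--Veech volumes \cite{Ag}. In
those cases one starts from exact formulas or recursions. None is available
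here. We deduce Theorem~\ref{tm:mass} from a count in which the periods need
not tend to infinity.

\begin{Theorem}\label{tm:count}
There is $d_0$ such that for all $d\geq d_0$ and all
$\un=(n_1,\dots,n_{2d-2})$ with $\min_jn_j\geq4$,
\[\#\Stab(\un)\cdot N(\un)=\frac{(2d-2)!}{d!\,d^{d+1}}\,d^{|\un|}
\left(1+O(d^{-1/54})\right).\]
\end{Theorem}

The main term equals $h_d\,d^{|\un|-m}$. This is the topological degree of the
Hurwitz correspondence on $\cM_{0,|\un|}$ induced by Thurston's pull-back map
\cite{Ko,Ra}, whose fixed points are the critically marked centers of the
components. Theorem~\ref{tm:count} thus says that in large degree this
correspondence has asymptotically as many fixed points as sheets. This fails
in fixed degree: for $d=2$ the ratio tends to $1.50\ldots$ by \eqref{eq:M2}.

\begin{Corollary}\label{cor:n0}
If $d$ is large enough, then $N(\un)>0$ whenever $\min_jn_j\geq4$. There is an
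absolute constant $n_0$ such that $N(\un)>0$ for every $d\geq2$ and every
$\un$ with $\min_jn_j\geq n_0$.
\end{Corollary}

Some lower bound on the periods is needed, since at most $d$ fixed points can
be attracting.

The heart of the paper is the following extension of Hurwitz's formula. Let
$W$ be the variety of tuples $(f,c_1,\dots,c_m)$, where $f\in\rat_d$ fixes
$0$, $1$ and $\infty$, and $c_1,\dots,c_m$ are pairwise distinct critical
points of $f$.

\begin{Theorem}\label{tm:degree}
For $d\geq d_0$ and all $n_1,\dots,n_m\geq1$, the map $W\to(\P^1)^m$ given by
$(f^{n_1}(c_1),\dots,f^{n_m}(c_m))$ has degree
$d^3h_d\,d^{|\un|-m}\left(1+O(d^{-1/54})\right)$.
\end{Theorem}

When all $n_j=1$ the degree is exactly $d^3h_d$. We pass to general $\un$ by
changing one coordinate at a time, as in Lindeberg's proof of the central
limit theorem. There are $2d-2$ steps, so each must cost a proportion
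$o(1/d)$. At the $j$-th step, solutions are lost at degenerate maps for which
$f(c_j)$ falls into a hole, in the sense of \cite{DeM2}. The direct bound for
this loss is too large. In Section~\ref{sec:holes} we show that the loss forces
a coincidence among the \emph{other} points $(c_p,f(c_p))$. These points move
slowly, and an interpolation determinant shows that such coincidences are
rare. The degrees needed for this are computed in Section~\ref{sec:hurwitz}.
Theorems~\ref{tm:mass} and~\ref{tm:count} are proved in
Section~\ref{sec:count}.

From \cite{GOV} we use \eqref{eq:GOV}, the parametrization of hyperbolic
components by multipliers, and the idea of counting components through maps
with generic multipliers. Lemma~\ref{lm:return} is a non-archimedean form of a
lemma of Przytycki \cite{Pr}, used in a similar way in \cite{GOV,GOV2}. The
classes $\Psi_a$ of \S\ref{sec:clusters} are modelled on Kapranov's
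description of the $\psi$-classes \cite{Ka}, and interpolation determinants
come from Diophantine geometry \cite{BP}.

\begin{remark}
We do not obtain an exact formula like \eqref{eq:M2} for any $d\geq3$, and we
have not computed $d_0$ or $n_0$. The exponent $1/54$ is not optimized. The
upper bounds in Theorems~\ref{tm:mass}, \ref{tm:count} and~\ref{tm:degree} are
proved with error $O(d^{-1/2})$.
\end{remark}

\section{Preliminaries}

From now on $d$ is assumed to be larger than an absolute constant.

\subsection{Nef classes and volumes}

Let $X$ be an irreducible smooth projective variety of dimension $m$. For real
divisor classes we write $A\leq A'$ when $A'-A$ is pseudo-effective. By
\cite{BDPP}, this holds as soon as $A\cdot B\leq A'\cdot B$ for every
irreducible curve $B$ not contained in some fixed proper closed subset. We
call such curves \emph{general}. An inequality $A\leq A'$ may be intersected
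with $m-1$ nef classes, and it implies $\vol(A)\leq\vol(A')$. For $A$ nef,
$\vol(A)=A^m$.

Let $A,N,N_1,\dots,N_k$ be nef, and let $\Omega$ be a product of $m-k$ nef
classes. The inequalities of Khovanskii--Teissier and of Siu read
\begin{align}
(N_1\cdots N_k\cdot\Omega)^k&\geq\prod_{i=1}^k(N_i^k\cdot\Omega),\label{eq:KT}\\
\vol(A-N)&\geq A^m-m\,A^{m-1}\cdot N;\label{eq:Siu}
\end{align}
see \cite[\S1.6 and \S2.2]{La}.

\subsection{The space $W$ and its nef classes}

The variety $W$ is smooth of dimension $m$. It is irreducible, being dominated
by an open subset of the totally marked moduli space, see \cite[\S9]{Mi} and
\cite[\S6.1]{GOV}. Set $v_j:=f(c_j)$. A point of $W$ is the same as a cover
with labelled simple critical points, together with one preimage of each of
$0,1,\infty$. Hence $(v_1,\dots,v_m):W\to(\P^1)^m$ has degree
\[\cH:=d^3h_d .\]
Besides the value of $h_d$, we use one more case of Hurwitz's formula
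\cite{Hu,GJ}. The number of covers with prescribed branch points, one of them
having a $3$-cycle as monodromy and the other $2d-4$ being simple, is
\begin{equation}\label{eq:cusp}
h'_d=\frac92\,\frac{(2d-4)!}{(d-3)!}\,d^{d-5}.
\end{equation}

Let $p_n(f,w)$ be the $n$-th multiplier polynomial, see \cite[\S2.4]{GOV}. It
is a polynomial in $w$ with leading coefficient $\pm1$, whose coefficients are
regular functions on $\rat_d$. If $f^n$ has only simple fixed points, its
roots are the multipliers of the cycles of exact period $n$.

In each argument, $X$ is a smooth projective compactification of $W$ to which
the finitely many morphisms under consideration extend. We use the following
nef classes on $X$:
\begin{itemize}
\item $H$ is the pull-back of the hyperplane class by
$f\in\rat_d\subset\P^{2d+1}$, and $H':=H/(d-1)$;
\item $D_{j,n}$ is the pull-back of a point by $f^n(c_j)$;
\item $\Gamma_j:=D_{j,0}$, $Y_j:=D_{j,1}$ and $\Gamma:=\sum_j\Gamma_j$;
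\item $P_n$ is the pull-back of the hyperplane class by the coefficients of
$p_n(f,\cdot)$.
\end{itemize}
Note that $D_{j,n}^2=0$ and $Y_1\cdots Y_m=\cH$. We put
$Y_{\hat\jmath}:=\prod_{i\neq j}Y_i$.

\subsection{Degrees along a curve}

Let $B$ be a smooth projective curve with a morphism to $X$ whose image meets
$W$. It defines a point $(f,c_1,\dots,c_m)$ of $W$ over $\C(B)$. For $x\in B$,
extend the absolute value $e^{-\mathrm{ord}_x}$ to a complete algebraically
closed field $\K$ with value group $\mathbb R_{>0}$. A real quantity $\varphi$
attached to $f$ over such a field has a \emph{degree}
$\deg\varphi:=\sum_{x\in B}\varphi_x$. In computations on $B$, a divisor class
stands for its degree on $B$. We may replace $B$ by a finite cover.

Vectors and forms over $\K$ carry the maximum norm of their coefficients. The
chordal distance is $[z,z']=|z\wedge z'|/(\|z\|\|z'\|)$, and we set
$\la z,z'\ra:=-\log[z,z']$. For a homogeneous lift $F$ of $f$, put
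\[E(z):=-\log\frac{\|F(z)\|}{\|F\|\,\|z\|^d},\qquad
r:=-\log\frac{|\Res F|}{\|F\|^{2d}} .\]
Then $0\leq E(z)\leq r$, and $E(z)>0$ exactly when $z$ reduces to a hole, that
is, to a common zero of the reduced coordinates of $F$. For $z\neq z'$ in
$\P^1(\C(B))$, the product formula gives
\begin{equation}\label{eq:deg}
\begin{gathered}
\deg\la z,z'\ra=\deg z+\deg z',\qquad\deg r=2dH,\\
\deg E(z)=H+d\deg z-\deg f(z).
\end{gathered}
\end{equation}
The Jacobian $JF$ is quadratic in $F$ and its roots are the $c_j$. By Gauss's
lemma,
\begin{equation}\label{eq:Gamma}
\Gamma\leq2H .
\end{equation}
The polynomial $F(z)\wedge F(z')$ is divisible by $z\wedge z'$, and the chordal
derivative is $f^\#(z)=|JF(z)|\,\|z\|^2/\|F(z)\|^2$. Hence
\begin{equation}\label{eq:lip}
[f(z),f(z')]\leq e^{2r}[z,z'],\qquad
\log f^\#(z)\leq2E(z)-\sum_j\la z,c_j\ra .
\end{equation}

\begin{lemma}\label{lm:iterate}
For $n\geq1$, the class $\bar D_{j,n}:=d^{1-n}D_{j,n}$ satisfies, on $B$,
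\[Y_j-2H'-\frac1d\deg E(v_j)\leq\bar D_{j,n}\leq Y_j+H'.\]
\end{lemma}

\begin{proof}
By \eqref{eq:deg},
$\bar D_{j,n}=Y_j+\sum_{i=1}^{n-1}d^{-i}\bigl(H-\deg E(f^i(c_j))\bigr)$. For
the upper bound use $E\geq0$. For the lower bound use $\deg E\leq2dH$ in the
terms with $i\geq2$.
\end{proof}

\subsection{Clusters of critical points}\label{sec:clusters}

For $s>0$, the relation $\la z,z'\ra>s$ is an equivalence relation on
$\P^1(\K)$. We call its classes the \emph{discs of depth $s$}. Let $k(U)$ be
the number of critical points in a disc $U$. For a function $\varphi$ on the
integers with $\varphi(0)=\varphi(1)=0$, set
\[I(\varphi):=\int_0^\infty\sum_{U\text{ of depth }s}\varphi(k(U))\,ds .\]
For example, $I\bigl(\binom k2\bigr)=\sum_{p<q}\la c_p,c_q\ra$ has degree
$(m-1)\Gamma$. For an integer $a\geq2$, put
\[w_a(k):=k\min\{(k-1)/a,\,1\},\qquad\theta_a:=I(k\mathbf 1_{k>a})\leq I(w_a).\]

\begin{lemma}\label{lm:Psi}
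There is a nef class $\Psi_a$ on $X$ such that
$\Psi_a\leq\deg I(w_a)\leq2\Psi_a$ on every curve $B$ as above.
\end{lemma}

\begin{proof}
Take an index $p$ and a set $Q$ of indices other than $p$. Write
$c_q=(c_{q,0}:c_{q,1})$. The functions $1$ and
$c_{p,\alpha}c_{q,\beta}/(c_p\wedge c_q)$, for $q\in Q$ and
$\alpha,\beta\in\{0,1\}$, define a morphism from $W$ to a projective space.
The corresponding nef class has degree $\deg\max_{q\in Q}\la c_p,c_q\ra$ on
$B$, with $\max\emptyset=0$.

Choose $Q$ at random, keeping each index independently with probability $1/a$.
Let $\Psi_a$ be the sum over $p$ of the expected values of these classes. A
disc containing $k$ critical points contributes for a given $p$ when it
contains $c_p$ and some $c_q$ with $q\in Q$. So $\Psi_a$ has the same degree
as $I(\psi)$, where $\psi(k)=k(1-(1-1/a)^{k-1})$. Finally
$\psi\leq w_a\leq2\psi$.
\end{proof}

\subsection{Images of discs}

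We refer to \cite[Chapter 9]{BR} and \cite[\S3]{Fa} for the action of $f$ on
the Berkovich line over $\K$. We denote the Gauss point by $\zeta_0$.

Let $U$ be an open Berkovich disc with boundary point $\zeta$. There are an
open disc $U'$ with boundary point $f(\zeta)$ and integers $\mu\geq1$,
$\tau\geq0$ with the following properties. Each point of $U'$ has $\tau+\mu$
preimages in $U$, and every other point has $\tau$ preimages in $U$. A short
segment leaving $\zeta$ into $U$ is mapped to a segment leaving $f(\zeta)$
into $U'$, and lengths are multiplied by $\mu$. We call $U'$ the \emph{disc
associated with $U$}. As the residue characteristic is zero,
\begin{equation}\label{eq:RH}
k(U)=2\tau+\mu-1 .
\end{equation}
Indeed, choose coordinates in the source and in the target for which
$\zeta=f(\zeta)=\zeta_0$. Write the reduction of $F$ as $hG$, with $G$
non-degenerate. Then $\tau$ is the order of $h$ and $\mu$ is the local degree
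of $G$ at the residue class $U$, and $J(hG)=(d/\deg G)\,h^2JG\neq0$.

Each component of $f^{-1}(U')$ is a finite intersection of open discs with
pairwise disjoint complements, and $U'$ is associated with each of them.

\section{Degenerations along Hurwitz curves}\label{sec:hurwitz}

\subsection{Collisions of two critical values}

The next statement makes precise the idea that, when a single critical value
moves over the sphere, the map and its critical points move very little.

\begin{proposition}\label{prop:hurwitz}
For every $j$ and every integer $2\leq a\leq d$,
\[H\cdot Y_{\hat\jmath}\leq Cd^{-1/2}\cH\quad\text{and}\quad
\Psi_a\cdot Y_{\hat\jmath}\leq Ca^{-1/2}\cH .\]
\end{proposition}

\begin{proof}
The class $Y_{\hat\jmath}$ is represented by the smooth, possibly disconnected,
curve $B=\{v_i=\alpha_i,\ i\neq j\}$, with generic constants $\alpha_i$. We
list the points of $B$ at which $r>0$ or two critical points collide. This is
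the classical description of the boundary of Hurwitz space \cite{HM}.

Such a point lies over $v_j=\alpha_i$ for some $i$. Let $\pi_i,\pi_j$ be the
transpositions attached to the two colliding branch points. If they are
disjoint, the limit is a point of $W$. Two cases remain.

(i) \emph{The product $\pi_i\pi_j$ is a $3$-cycle.} The limit map has degree
$d$ and one double critical point, so $r=0$. The local model is $z^3-3t^2z$,
where $t$ is a local parameter on $B$. Thus $\la c_i,c_j\ra=1$ and
$I(w_a)=2/a$. By \eqref{eq:cusp}, the number of these points is
$(m-1)d^3h_d'\leq\frac94\cH$.

(ii) \emph{$\pi_i=\pi_j$.} The other $2d-4$ transpositions have two orbits.
The limit cover is a union of two spheres, which meet at a node over
$\alpha_i$. Here $t=v_j-\alpha_i$ is a local parameter on $B$. Near the node
the cover is $(x,y)\mapsto\alpha_i+t/2+x+y$ on $\{xy=t^2/16\}$. Hence
$f^{-1}(\zeta_0)$ consists of two points at distance $2$. The Gauss point of
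the source is the one whose sphere carries at least two of the three marked
preimages. Let $d-\delta$ be the degree of this sphere and $\delta$ that of
the other one.

Compute $r$ as the sum of the $\la z,z'\ra$ over the preimages $z$ and $z'$ of
two generic constants. This gives $r=2\delta^2$. The discs containing several
critical points are nested, have depth at most $2$, and contain at most
$2\delta$ of them. Hence $I(w_a)\leq8\min\{\delta^2/a,\delta\}$.

To count these points, choose $i$, the $2\delta-2$ branch points of the second
sphere, two covers with a marked point over $\alpha_i$, and the three marked
preimages. Their number is
\[b_\delta=(2d-3)\binom{2d-4}{2\delta-2}\cdot\delta h_\delta\cdot
(d-\delta)h_{d-\delta}\cdot(d-\delta)^2(d+2\delta).\]
By Stirling's formula,
\[\frac{b_\delta}{\cH}=\frac{d+2\delta}{(2d-2)\,\delta^2}\binom d\delta
\frac{\delta^\delta(d-\delta)^{d-\delta}}{d^d}
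\leq C\delta^{-5/2}\sqrt{\frac d{d-\delta}} .\]

By \eqref{eq:deg} we get
$2d\,H\cdot B=\sum_{\delta=1}^{d-1}2\delta^2b_\delta\leq Cd^{1/2}\cH$. By
Lemma~\ref{lm:Psi},
\[\Psi_a\cdot B\leq\frac{9}{2a}\cH+8\sum_{\delta=1}^{d-1}
\min\{\delta^2/a,\delta\}\,b_\delta\leq Ca^{-1/2}\cH.\qedhere\]
\end{proof}

\subsection{Application: upper bounds for mixed products}

\begin{lemma}\label{lm:mixed}
Let $\Xi$ be nef and let $\xi>0$ satisfy $\Xi\cdot Y_{\hat\jmath}\leq\xi\cH$
for all $j$. Then
\begin{enumerate}
\item $\prod_i(Y_i+\Xi)\leq\cH/(1-m\xi)$ if $m\xi<1$;
\item $\sum_j\Xi\cdot\prod_{i\neq j}(Y_i+H')\leq8m\xi\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S$ be a set of $k\geq1$ indices. Put $A=\sum_{i\in S}Y_i$ and
$\Omega=\prod_{i\notin S}Y_i$. Since $Y_i^2=0$, we have $A^k\Omega=k!\,\cH$ and
$\Xi A^{k-1}\Omega\leq k!\,\xi\cH$. Inequality \eqref{eq:KT}, applied to
$\Xi,A,\dots,A$, gives $\Xi^k\Omega\leq k!\,\xi^k\cH$. Summing over $S$ bounds
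the product by $\cH\sum_k\binom mkk!\,\xi^k\leq\cH\sum_k(m\xi)^k$.

(2) By Proposition~\ref{prop:hurwitz}, $m\,H'\cdot Y_{\hat\jmath}\leq\cH/4$.
Hence (1) gives
\[\prod_i\Bigl(Y_i+H'+\frac{\Xi}{4m\xi}\Bigr)\leq2\cH .\]
All the classes are nef, so we may keep only the terms of degree one in $\Xi$.
\end{proof}

\section{Critical values rarely fall into holes}\label{sec:holes}

Fix an index $j$. We want to bound $\deg E(v_j)$ by nef classes whose
intersection with $Y_{\hat\jmath}$ is $o(\cH)$. The bound $E\leq r$ only gives
$O(d^{1/2}\cH)$.

Assume that no critical point of $f$ is fixed, which holds on a general curve.
Set
\[\sigma_1:=\max_{p\neq j}\la c_p,v_p\ra,\qquad
\sigma_2:=\max_{p\neq q,\ p,q\neq j}\min\{\la c_p,c_q\ra,\la v_p,v_q\ra\},\]
and $\sigma:=\max\{\sigma_1,\sigma_2\}$. These quantities involve neither
$c_j$ nor $v_j$.

\subsection{Reduction to the other critical points}

\begin{lemma}\label{lm:tree}
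For all integers $a,a'\geq2$,
\[E(v_j)\leq\theta_a+(a+1)\Bigl(\frac rd+(2a'+2)\sigma+2\theta_{a'}\Bigr).\]
\end{lemma}

\begin{proof}
Let $U_s$ be the open Berkovich disc of depth $s$ containing $v_j$, with
boundary point $\zeta_s$. Let $U'_s$, $\mu(s)$, $\tau(s)$ be the data
associated with $U_s$, and put $k(s)=k(U_s)$. Let $\delta(s)$ be the number of
preimages of $\zeta_0$ in $U_s$. The functions $k$ and $\delta$ are
non-increasing. So is $\tau$, because $\tau(s)$ is the least number of
preimages in $U_s$ of a point.

Let $u(s)$ be the distance from $\zeta_0$ to $f(\zeta_s)$. The function $u$ is
continuous and piecewise affine. Except for finitely many $s$, we have
$u(s)>0$ and one of the following holds:
\begin{itemize}
\item $u'(s)=\mu(s)$, $\zeta_0\notin U'_s$ and $\delta(s)=\tau(s)$;
\item $u'(s)=-\mu(s)$, $\zeta_0\in U'_s$ and $\delta(s)=\tau(s)+\mu(s)$.
\end{itemize}
We ignore the exceptional values of $s$. By \eqref{eq:RH}, both $\mu$ and
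$\delta$ are at most $k+1$.

\smallskip
(i) Take $w$ outside finitely many residue classes, and normalize
$\|w\|=1$. Then $|F(v_j)\wedge w|=\|F(v_j)\|$ and $\|F\wedge w\|=\|F\|$, and
$w$ has $\delta(s)$ preimages in $U_s$. Hence
\[E(v_j)=\sum_{f(z)=w}\la v_j,z\ra=\int_0^\infty\delta(s)\,ds .\]
Let $\ell$ be the length of the interval on which $\delta>0$. Since
$\delta\leq a+1+k\mathbf 1_{k>a}$, we obtain
\begin{equation}\label{eq:Eell}
E(v_j)\leq\theta_a+(a+1)\ell .
\end{equation}

\smallskip
(ii) We have $u(0)\leq r/d$. Indeed, after an isometry of the target,
$f(\zeta_0)$ corresponds to the disc $\{|z|\leq e^{-u(0)}\}$. Then
$F=(F_0,F_1)$ with $\|F_0\|=e^{-u(0)}\|F_1\|$, and
$|\Res F|\leq\|F_0\|^d\|F_1\|^d$.

\smallskip
(iii) We claim that
\begin{equation}\label{eq:claim}
\text{if $s<\ell$ and $u'(s)>0$, then }\min\{s,u(s)\}\leq\sigma .
\end{equation}
In this case $U'_s$ is a disc of depth $u(s)$. Let $V\subset U_s$ be the
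component of $f^{-1}(U'_s)$ with $\zeta_s$ in its boundary. Write
$V=V_0\cap\dots\cap V_n$, where $V_0=U_s$ and the $V_i$ are open discs with
disjoint complements and with data $\mu_i,\tau_i$. We have $n\geq1$, because
$U_s$ contains a preimage of $\zeta_0\notin U'_s$.

A point outside $U'_s$ has no preimage in $V$, so $\sum_i(d-\tau_i)=d$. By
\eqref{eq:RH}, the complement of $V_i$ contains $2(d-\tau_i)-\mu_i-1$ critical
points. The number of critical points in $V$ is therefore
\[2d-2-2d+\sum_{i=0}^n(\mu_i+1)\geq2 .\]
Let $c_p,c_q$ be two of them. They lie in $U_s$, and $v_p,v_q$ lie in $U'_s$.
If $p,q\neq j$, then $\min\{s,u(s)\}\leq\sigma_2$. If $q=j$, then
$\la c_p,v_j\ra>s$ and $\la v_p,v_j\ra>u(s)$, so that
$\min\{s,u(s)\}\leq\la c_p,v_p\ra\leq\sigma_1$. This proves \eqref{eq:claim}.

\smallskip
(iv) Suppose $\ell>\sigma$. Let $\nu$ be the number of maximal subintervals of
$(\sigma,\ell)$ on which $u$ increases. By \eqref{eq:claim}, $u$ increases by
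at most $\sigma$ on each of them. As $|u'|\geq1$ and $u\geq0$,
\[\ell-\sigma\leq\int_\sigma^\ell|u'|\leq u(\sigma)+2\nu\sigma .\]
On each of these intervals $\tau=\delta\geq1$. When $u$ starts to decrease we
have $\tau<\delta$, so $\tau$ drops strictly. Hence $\tau(s)\geq\nu$, and thus
$k(s)\geq2\nu$, for all $s<\sigma$. This gives
$2\nu\sigma\leq\int_0^\sigma k$. Moreover
$u(\sigma)\leq u(0)+\int_0^\sigma(k+1)$. Together with (ii),
\[\ell\leq\frac rd+2\sigma+2\int_0^\sigma k(s)\,ds
\leq\frac rd+(2a'+2)\sigma+2\theta_{a'} .\]
The resulting bound is also true when $\ell\leq\sigma$. We conclude by
\eqref{eq:Eell}.
\end{proof}

\subsection{An interpolation determinant}

Bounding $\sigma_2$ by a sum over all pairs $p,q$ would lose too much. We use
instead a single function which vanishes for every pair. Let $a\geq4$ be even
and put $b:=\lceil m/a\rceil$, so that $b-1\leq(m-1)/a$.

\begin{lemma}\label{lm:indep}
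On a dense Zariski open subset of $W$, the $m$ points
$(c_p,v_p)\in\P^1\times\P^1$ impose independent conditions on the forms of
bidegree $(b-1,a-1)$.
\end{lemma}

\begin{proof}
Since $W$ is irreducible, one example is enough. For $1\leq i<d$, give the
transposition $(i,i+1)$ the colour $i$ modulo $a/2$. Transpositions of the
same colour are disjoint, and there are at most $b$ of them. Let
$\pi_1,\dots,\pi_{a/2}$ be the products of the colour classes. The sequence
$\pi_1,\dots,\pi_{a/2},\pi_{a/2},\dots,\pi_1$ has product $1$, generates a
transitive group, and has total ramification $2d-2$.

By the Riemann existence theorem, it gives a point of $W$ with at most $a$
critical values and at most $b$ critical points above each of them. Given $p$,
we can therefore cover all the points $(c_q,v_q)$ with $q\neq p$ by $a-1$
horizontal and $b-1$ vertical lines which avoid $(c_p,v_p)$.
\end{proof}

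\begin{lemma}\label{lm:det}
On a general curve, $\deg\sigma\leq a\sum_{p\neq j}Y_p+2H+2\Psi_a$.
\end{lemma}

\begin{proof}
By \eqref{eq:deg} and \eqref{eq:Gamma}, $\deg\sigma_1\leq2H+\sum_{p\neq j}Y_p$.

Consider the matrix whose rows are indexed by $p\neq j$ and list the monomials
of bidegree $(b-1,a-1)$ in $(c_p,v_p)$. By Lemma~\ref{lm:indep}, it has a
non-zero minor $\Delta$ of size $m-1$ over $\C(B)$. At each $x\in B$ we
compute $|\Delta|$ with lifts of the $c_p$ and $v_p$ of norm one. The product
formula gives
\begin{equation}\label{eq:degDelta}
\deg(-\log|\Delta|)=\sum_{p\neq j}\bigl((b-1)\Gamma_p+(a-1)Y_p\bigr).
\end{equation}
Put $\chi(k)=\max\{0,\frac{(k-2)^2}{2a}-\frac k2\}$ for $k\geq2$, and
$\chi(0)=\chi(1)=0$. We claim that
\begin{equation}\label{eq:Delta}
-\log|\Delta|\geq\sigma_2+I(\chi).
\end{equation}

Let $p,q$ realize $\sigma_2$. Rescaling by units, we may assume that the lifts
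of $c_p$ and $c_q$ differ by a vector of norm at most $e^{-\sigma_2}$, and
likewise for $v_p$ and $v_q$. Subtract row $q$ from row $p$. The new entries
have absolute value at most $e^{-\sigma_2}$. Expanding along row $p$, we see
that it suffices to bound each cofactor by $e^{-I(\chi)}$.

In a cofactor, group the columns according to their monomial in $v$, and apply
the Laplace expansion. Each term corresponds to a partition of the indices
other than $j$ and $p$ into at most $a$ blocks. It is the product of monomials
in the $v_i$ and, for each block, of a determinant of monomials in the $c_i$.
This determinant is divisible over $\mathbb Z$ by the product of the
$c_i\wedge c_{i'}$ over the pairs in the block. The term is thus at most
$\exp(-\sum\la c_i,c_{i'}\ra)$, where the sum is over the pairs lying in a
common block. A disc containing $k\geq2$ critical points contains at least
$k-2$ of those under consideration. By convexity it contains at least
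$\chi(k)$ such pairs. This proves \eqref{eq:Delta}.

Now $(b-1)\Gamma\leq\frac{m-1}a\Gamma=\deg I\bigl(\frac1a\binom k2\bigr)$.
Furthermore $\frac1a\binom k2-\chi(k)\leq w_a(k)$. This is clear if
$k-1\leq a$, and otherwise the left side is at most $2k/a+k/2\leq k$. By
\eqref{eq:degDelta}, \eqref{eq:Delta} and Lemma~\ref{lm:Psi},
\[\deg\sigma_2\leq(a-1)\sum_{p\neq j}Y_p+\deg I(w_a)
\leq(a-1)\sum_{p\neq j}Y_p+2\Psi_a .\qedhere\]
\end{proof}

\subsection{The proof of Theorem~\ref{tm:degree}}

Let $\kappa$ be the least even integer with $\kappa\geq d^{1/27}$. Apply
Lemma~\ref{lm:tree} with $(a,a')=(\kappa,\kappa^3)$, and Lemma~\ref{lm:det}
with $a=\kappa^9$. Since $\deg\theta_a\leq2\Psi_a$, on a general curve we get
\begin{equation}\label{eq:key}
\deg E(v_j)\leq\Xi+C\kappa^{13}\sum_{p\neq j}Y_p,
\end{equation}
where $\Xi$ is the nef class
\[\Xi:=2\Psi_\kappa+(\kappa+1)\Bigl(2H+(2\kappa^3+2)(2H+2\Psi_{\kappa^9})
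+4\Psi_{\kappa^3}\Bigr).\]
By Proposition~\ref{prop:hurwitz}, for every index $i$,
\[\Xi\cdot Y_{\hat\imath}\leq C\bigl(\kappa^{-1/2}+\kappa^4d^{-1/2}
+\kappa^4\kappa^{-9/2}+\kappa\,\kappa^{-3/2}\bigr)\cH\leq C\kappa^{-1/2}\cH .\]

Write $\bar D_j=\bar D_{j,n_j}$. The degree in Theorem~\ref{tm:degree} is
$d^{|\un|-m}\,\bar D_1\cdots\bar D_m$. Lemma~\ref{lm:iterate},
Proposition~\ref{prop:hurwitz} and Lemma~\ref{lm:mixed}(1) give the upper
bound
\[\bar D_1\cdots\bar D_m\leq\prod_i(Y_i+H')\leq(1+Cd^{-1/2})\cH .\]

For the lower bound, put
\[\Omega_j:=\prod_{i<j}\bar D_i\prod_{i>j}Y_i,\qquad
\Omega_j^+:=\prod_{i\neq j}(Y_i+H').\]
By Lemma~\ref{lm:iterate}, $N\cdot\Omega_j\leq N\cdot\Omega_j^+$ for every nef
class $N$. If $p>j$, then $Y_p\cdot\Omega_j=0$. If $p<j$, we use
$\bar D_p\leq Y_p+H'$ and $Y_p^2=0$ to get
\[Y_p\cdot\Omega_j\leq H'\cdot Y_p\prod_{i\neq j,p}(Y_i+H')
\leq H'\cdot\Omega_j^+.\]
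Lemma~\ref{lm:iterate} and \eqref{eq:key} now yield
\[\cH-\bar D_1\cdots\bar D_m=\sum_j(Y_j-\bar D_j)\cdot\Omega_j
\leq\sum_j\Bigl(\frac1d\,\Xi+C\kappa^{13}H'\Bigr)\cdot\Omega_j^+ .\]
By Lemma~\ref{lm:mixed}(2), the right side is at most
\[Cm\bigl(d^{-1}\kappa^{-1/2}+\kappa^{13}d^{-3/2}\bigr)\cH\leq Cd^{-1/54}\cH .\]
This proves Theorem~\ref{tm:degree}.\qed

\section{Counting hyperbolic components: the mass of $\mu_\bif$}
\label{sec:count}

\subsection{Multipliers and returns of critical points}

We first compare the class $P_n$ with the classes $D_{j,n}$.

\begin{lemma}\label{lm:return}
Let $f$ be defined over $\K$ and let $c$ be a critical point such that
$\beta:=\la f^n(c),c\ra>4nr$. Then $f^n$ has a fixed point $z$ with
$\la z,c\ra\geq\beta$.
\end{lemma}

\begin{proof}
Conjugating by an isometry, we may assume $c=0$. Put $M=2nr$. By
\eqref{eq:lip}, $f^n$ maps $\{|z|<e^{-M}\}$ into the open unit disc. Its Taylor
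coefficients therefore satisfy $|g_i|\leq e^{iM}$. Also $|g_0|=e^{-\beta}$ and
$g_1=0$. On $\{|z|\leq e^{-\beta}\}$, for $i\geq2$, we have
$|g_iz^{i-1}|\leq e^{2M-\beta}<1$. Hence $f^n$ is a contraction of this disc
into itself.
\end{proof}

\begin{proposition}\label{prop:P}
For every $n\geq4$, we have $d^{1-n}P_n\geq\sum_j\bar D_{j,n}-(C/d)H$.
\end{proposition}

\begin{proof}
Take a general curve, on which the fixed points of $f^n$ are simple and have
non-zero multipliers. Let $k$ divide $n$. By Gauss's lemma and the product
formula,
\[P_k=\deg\sum\log^+|\lambda|=\deg\sum\log^+|1/\lambda|,\]
where $\lambda$ runs over the multipliers of the cycles of exact period $k$.

Fix $x\in B$ and put $\beta_j=\la f^n(c_j),c_j\ra$. For each $j$ with
$\beta_j>4nr$, let $z_j$ be given by Lemma~\ref{lm:return}. The points $z_j$
lie in at most $m$ cycles. By \eqref{eq:lip}, the multiplier of such a cycle
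$\mathcal C$ satisfies
\[\log|1/\lambda|=-\sum_{z\in\mathcal C}\log f^\#(z)
\geq\sum_{j:\,z_j\in\mathcal C}\beta_j-2nr .\]
So the sum of $\log^+|1/\lambda|$ over all the cycles of period dividing $n$
is at least $\sum_j\beta_j-6mnr$. Taking degrees and using \eqref{eq:deg},
\begin{equation}\label{eq:Plower}
\sum_{k\mid n}P_k\geq\sum_jD_{j,n}-24nd^2H .
\end{equation}

To remove the proper divisors of $n$, we show that $P_k\leq4d^kH$. Pass to a
cover of $B$ over which the $d^k+1$ fixed points of $f^k$ are rational. They
are the roots of the form $F^k(z)\wedge z$, whose coefficients have degree
$(d^k-1)/(d-1)$ in $F$. So the sum of their degrees is at most
$\frac{d^k-1}{d-1}H$. As $f$ permutes them, \eqref{eq:lip} and \eqref{eq:deg}
give
\[P_k\leq2\sum_{z\in\Fix(f^k)}\deg E(z)
=2(d^k+1)H+2(d-1)\sum_{z\in\Fix(f^k)}\deg z\leq4d^kH .\]
With \eqref{eq:Plower}, we obtain
$P_n\geq\sum_jD_{j,n}-(24nd^2+8d^{n/2})H$. It remains to note that
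$d^{1-n}(24nd^2+8d^{n/2})\leq C/d$ for $n\geq4$.
\end{proof}

\subsection{Marked centers}

We use the following result from \cite[\S6.2]{GOV}. Consider a hyperbolic
component of type $\un$ in the moduli space of maps with marked fixed points.
The critical points can be marked over it, and the multipliers of the $m$
attracting cycles map it biholomorphically onto $\D^m$. In particular, each
component of type $\un$ in $\cM_d$ contains exactly one postcritically finite
class, its \emph{center}.

Assume $\min_jn_j\geq4$. Let $\widehat N(\un)$ be the number of conjugacy
classes of tuples $(f,c_1,\dots,c_m)$ in which the critical points $c_j$ lie
in distinct cycles, of exact periods $n_j$.

\begin{lemma}\label{lm:aut}
We have $0\leq\#\Stab(\un)\,N(\un)-\widehat N(\un)\leq
m^24^md^{-m/2}d^{|\un|}$.
\end{lemma}

\begin{proof}
Let $f$ be a center. An automorphism of $f$ which fixes a critical point fixes
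its cycle pointwise, so it is the identity. Hence $f$ contributes
$\#\Stab(\un)/\#\mathrm{Aut}(f)$ to $\widehat N(\un)$. It suffices to bound
the number of centers with $\mathrm{Aut}(f)\neq\{1\}$.

Such an $f$ has an automorphism $\gamma$ of prime order $p$, which permutes
the critical points freely. We may assume that $\gamma(z)=e^{2i\pi/p}z$ and
that $1$ is a critical point of least period. Then $f$ lies in one of at most
$p$ linear subspaces of $\P^{2d+1}$, whose union is the fixed locus of
$\gamma$. Choose representatives $c_1=1,c_2,\dots,c_q$ of the $q=m/p$ orbits
of critical points, with non-decreasing periods $n_i'$. These periods are
determined by $\un$ and $p$, and their sum is $|\un|/p$.

In the product of this subspace with $\C^{q-1}$, the point $(f,c_2,\dots,c_q)$
solves
\[JF(c_i)=0,\qquad F^{n_i'}(c_i)\wedge c_i=0\qquad(1\leq i\leq q).\]
It is an isolated solution. Indeed, nearby solutions are centers of the same
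component, hence conjugate to $f$, and only finitely many conjugates of $f$
commute with $\gamma$ and have a critical point at $1$.

In affine coordinates the equations have degrees at most $2d$ and $2d^{n'_i}$.
By B\'ezout's inequality \cite[\S12.3]{Fu}, there are at most
$m^2(4d)^{m/2}d^{|\un|/2}$ centers with automorphisms. Multiply this by
$\#\Stab(\un)\leq(2d)^m$ and use $|\un|\geq4m$.
\end{proof}

\begin{lemma}\label{lm:PN}
We have
\[\frac1{m!}P_{n_1}\cdots P_{n_m}=(d^3-d)\,\widehat N(\un)
\leq\prod_j(D_{j,n_j}+\Gamma_j).\]
\end{lemma}

\begin{proof}
Let $\mathcal U\subset W$ be the set where the $c_j$ are attracted by distinct
cycles of exact periods $n_j$. Let
$(\lambda_1,\dots,\lambda_m):\mathcal U\to\D^m$ be their multipliers. Marking
the $d-2$ remaining fixed points is an unramified cover of $\mathcal U$. By
the result recalled above, the multiplier map is therefore a local
biholomorphism whose fibers all have the same cardinality.

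The fiber over $0$ has $(d+1)d(d-1)\widehat N(\un)$ points, since one has to
choose three of the $d+1$ fixed points in order. These points are isolated
solutions of the equations $f^{n_j}(c_j)=c_j$. The $j$-th equation defines a
member of a base point free linear system of class $D_{j,n_j}+\Gamma_j$.
Isolated solutions persist when these members are perturbed, which proves the
inequality.

For $w_j\in\C$, the equation $p_{n_j}(f,w_j)=0$ defines a divisor $Z_j(w_j)$ on
$X$ of class $P_{n_j}$. Each point of $X$ lies on $Z_j(w_j)$ for only finitely
many $w_j$. As $\dim(X\setminus W)<m$, for generic $w\in\D^m$ the intersection
$\bigcap_jZ_j(w_j)$ is contained in $W$. We may also assume that the $w_j$ are
distinct. The intersection then consists of the fiber of $\mathcal U$ over
$w$, with the critical points reordered in all $m!$ ways. Near each point of
this fiber, $p_{n_j}(\cdot,w_j)$ is a unit times $\lambda_j-w_j$, because the
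other cycles have different multipliers. So the intersection is transverse,
and the equality follows.
\end{proof}

\subsection{The proof of Theorem~\ref{tm:count}}

By Lemma~\ref{lm:iterate} and \eqref{eq:Gamma},
$D_{j,n_j}+\Gamma_j\leq d^{n_j-1}(Y_j+3H')$. Lemma~\ref{lm:PN},
Proposition~\ref{prop:hurwitz} and Lemma~\ref{lm:mixed}(1) then give
\begin{equation}\label{eq:upper}
(d^3-d)\,\widehat N(\un)\leq(1+Cd^{-1/2})\,\cH\,d^{|\un|-m}.
\end{equation}

For the lower bound, fix $n\geq4$ and put $A=\sum_j\bar D_{j,n}$. Since
$\bar D_{j,n}^2=0$, Theorem~\ref{tm:degree} gives
\[A^m=m!\prod_j\bar D_{j,n}\geq(1-Cd^{-1/54})\,m!\,\cH .\]
By Lemma~\ref{lm:iterate}, Proposition~\ref{prop:hurwitz} and
Lemma~\ref{lm:mixed}(2),
\[H\cdot A^{m-1}=(m-1)!\sum_jH\cdot\prod_{i\neq j}\bar D_{i,n}
\leq Cd^{-1/2}\,m!\,\cH .\]
Proposition~\ref{prop:P} and Siu's inequality \eqref{eq:Siu} now yield
\[(d^{1-n}P_n)^m\geq\vol\Bigl(A-\frac CdH\Bigr)
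\geq A^m-\frac{Cm}d\,H\cdot A^{m-1}\geq(1-Cd^{-1/54})\,m!\,\cH .\]
We apply this to each $n_j$. By Lemma~\ref{lm:PN} and \eqref{eq:KT},
\begin{equation}\label{eq:lower}
(d^3-d)\,\widehat N(\un)\geq\frac1{m!}\prod_j(P_{n_j}^m)^{1/m}
\geq(1-Cd^{-1/54})\,\cH\,d^{|\un|-m}.
\end{equation}

Finally,
\[\frac{\cH\,d^{-m}}{d^3-d}=\frac{(2d-2)!}{d!\,d^{d+1}}\bigl(1+O(d^{-2})\bigr),\]
and this tends to infinity with $d$ by Stirling's formula. On the other hand
$m^24^md^{-m/2}=O(1/d)$. Theorem~\ref{tm:count} follows from \eqref{eq:upper},
\eqref{eq:lower} and Lemma~\ref{lm:aut}.\qed

\subsection{The proofs of Theorem~\ref{tm:mass} and Corollary~\ref{cor:n0}}

Fix $d\geq d_0$ and let $\min_jn_j\to\infty$ in Theorem~\ref{tm:count}. The
error term does not depend on $\un$, so \eqref{eq:GOV} gives the first formula
of Theorem~\ref{tm:mass}. The second one follows from Stirling's formula.

For large $d$ the error term in Theorem~\ref{tm:count} is less than $1$ in
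absolute value. Hence $N(\un)>0$ whenever $\min_jn_j\geq4$. For each of the
finitely many remaining degrees, \eqref{eq:GOV} and the positivity of the mass
\cite{BB} provide a threshold for the periods. Corollary~\ref{cor:n0} holds
with $n_0$ the largest of these thresholds and $4$.\qed

\end{document}
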